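\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\hp}{\hat\partial}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\bD}{\mathbf D}
\newcommand{\tX}{\widetilde X}
\newcommand{\tY}{\widetilde Y}

\begin{document}
\title{Global stability of expanding barotropic fluid bodies in general relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}
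\maketitle

\begin{abstract}
We prove global existence, without symmetry, for the Einstein--Euler equations describing an isolated body of gas surrounded by vacuum. The initial density is small and the initial geometry is nearly flat. The velocity is close to an arbitrary field whose free streaming disperses; it may carry vorticity and be relativistic. The fluid is dust, or is barotropic with any adiabatic exponent $\gamma>1$ at vacuum, and its density and sound speed vanish smoothly at the surface. The spacetime is future geodesically complete, the body becomes self-similar, and the ADM mass splits exactly into the energy of the escaping gas and the energy of the emitted gravitational waves. As an application we find an open set of fluid data that collapse to a trapped surface from a geodesically complete past.
\end{abstract}

\section{Introduction}
An isolated body of ideal fluid and the spacetime around it evolve by
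\begin{equation}\label{EE}
R_{\mu\nu}-\tfrac12Rg_{\mu\nu}=8\pi T_{\mu\nu},\qquad T^{\mu\nu}=\rho h\,u^\mu u^\nu+pg^{\mu\nu},\qquad \nabla_\mu(\rho u^\mu)=0 .
\end{equation}
Here $u$ is the unit four-velocity, $\rho\ge0$ the rest-mass density, $p$ the pressure and $h=1+\int dp/\rho$ the enthalpy. At time $t$ the body occupies $\Omega_t=\{\rho(t,\cdot)>0\}$. Its boundary is free and moves with $u$. We consider the equations of state
\begin{equation}\label{eos}
p=0\quad\text{(dust)},\qquad\text{or}\qquad p=\rho^\gamma P(\rho^{\gamma-1}),\quad \gamma>1,\quad P\text{ smooth},\quad P(0)>0 .
\end{equation}
They include all polytropes and the degenerate Fermi gas.

Define $w\ge0$ by $h=1+w^2/2$. For small $\rho$, the quantity $\rho^{\gamma-1}$ is a smooth function of $w^2$. Hence so are $\theta=p/\rho$ and $n=d\log\rho/d\log w$, and $n(0)=2/(\gamma-1)$. For dust we put $w=\theta=0$ and $\gamma=n=2$. The Euler equations become
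\begin{equation}\label{euler}
\nabla_\mu(\rho u^\mu)=0,\qquad n\,u^\mu\pa_\mu w+w\nabla_\mu u^\mu=0,\qquad h\nabla_uu^\mu+w(g^{\mu\nu}+u^\mu u^\nu)\pa_\nu w=0 .
\end{equation}
We treat $\rho$ and $w$ as independent unknowns; the first two equations propagate the relation between them. The equation of state then enters only through $n$ and $\theta$. These two functions are unchanged by the scaling
\begin{equation}\label{scale}
g\to a^2g,\qquad \rho\to a^{-2}\rho,\qquad p(\cdot)\to a^{-2}p(a^2\,\cdot\,).
\end{equation}

\subsection{Model setup and statement of the main result}
Let $\cK\subset\R^3$ be compact, and let $\bar v$ be a smooth vector field near $\cK$ with $|\bar v|<1$. We call $(\cK,\bar v)$ \emph{dispersive} if, for every $\sigma\in[0,1]$, the map
\begin{equation}\label{disp}
\alpha\mapsto\sigma\alpha+(1-\sigma)\bar v(\alpha)
\end{equation}
is injective on $\cK$ and has invertible differential there. Equivalently, free particles launched with velocity $\bar v$ never meet or focus, even at infinite time. This holds, for example, if $\nabla\bar v+\nabla\bar v^T>0$ on a convex set containing $\cK$. The set $\cK$ need not be connected, so several bodies are allowed.

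By \eqref{scale} we may assume $\cK\subset\{|x|<1\}$. Fix $\kappa\in(\frac12,1)$ and a smoothly bounded neighborhood $\cO$ of $\cK$ such that $|\alpha|,|\bar v(\alpha)|<\kappa$ on $\overline\cO$ and all the maps \eqref{disp} embed $\overline\cO$.

The data are given on $\{t=1\}\cong\R^3$. They consist of a metric $\bar g$, a second fundamental form $\bar k$, functions $\rho_0,w_0$ supported in $\cK$ and related by the equation of state, and a vector field $v_0$ on $\cO$. The initial four-velocity is proportional to the sum of the unit normal and $v_0$. All these objects are smooth, and the constraint equations hold. Write
\[
\bar g_{ij}=\big(1+2m\chi_0(x)/|x|\big)\delta_{ij}+\bar g^1_{ij},
\]
where $\chi_0$ is a fixed cutoff vanishing near $0$ and equal to $1$ near infinity, and $\bar g^1\to0$ at infinity. For an integer $N\ge12$, the size of the data is
\begin{equation}\label{size}
\ep=|m|+\sum_{j\le N}\big\|\langle x\rangle^{\frac54+j}\nabla^j(\nabla\bar g^1,\bar k)\big\|_{L^2}+\|(\rho_0,w_0)\|_{H^N}+\|v_0-\bar v\|_{H^N(\cO)} .
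\end{equation}
The number $m$ is the ADM mass.

Let $\eta$ be the Minkowski metric. We use the variables
\[
\fg^{\mu\nu}=\sqrt{|g|}\,g^{\mu\nu},\qquad H=\eta^{-1}-\fg,\qquad u=u^0(1,v),\qquad\omega=x/|x| .
\]
We write $\hat H$ for the trace-free part of the projection of $H^{ij}$ to the plane $\omega^\perp$.

\begin{theorem}\label{main}
Fix an equation of state \eqref{eos}, a dispersive pair $(\cK,\bar v)$, $N\ge12$ and $0<\delta\le\frac1{20}$. Put $\lambda=\min\{\frac14,\gamma-1\}$. There are $\ep_0,C>0$, depending on the equation of state only through $n$ and $\theta$, such that data with $\ep\le\ep_0$ launch a smooth solution of \eqref{EE} on $[1,\infty)\times\R^3$, in harmonic coordinates, with the following properties.
\begin{enumerate}
\item[(i)] The spacetime is future causally geodesically complete, and
\[
|g-\eta|\le C\ep\,(t+|x|)^{-1+3\delta}.
\]
\item[(ii)] Let $\Phi_t$ be the flow of the fluid. Then $\Phi_t/t$ converges in $C^1(\cK)$ to an embedding $v_\infty$ within $C\ep$ of $\bar v$. There is a continuous function $\rho_\infty$, positive exactly on $v_\infty(\Omega_1)$, with
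\[
\sup_y|t^3\rho(t,ty)-\rho_\infty(y)|\le C\ep t^{-\lambda},\qquad \sup_{x\in\Omega_t}|v(t,x)-x/t|\le Ct^{-\lambda}.
\]
\item[(iii)] Put $r=|x|+2m\log|x|$. The news $\Xi(\mathsf u,\omega)=\lim_{t\to\infty}r\,\pa_t\hat H$, taken at fixed $\mathsf u=t-r$ and $\omega$, exists, and
\begin{equation}\label{balance}
m=\int\frac{\rho_\infty(y)}{1-|y|^2}\,dy+\frac1{32\pi}\int_\R\int_{S^2}|\Xi|^2\,d\omega\,d\mathsf u .
\end{equation}
\end{enumerate}
\end{theorem}

The last term in \eqref{balance} is the energy radiated to null infinity. Thus the final Bondi mass equals the rest energy plus the kinetic energy of the escaping gas. Reversing time gives a result on gravitational collapse.

\begin{corollary}\label{collapse}
For every equation of state \eqref{eos} there is a nonempty set of smooth asymptotically flat data on $\R^3$, with compactly supported fluid, whose developments are past causally geodesically complete and contain a closed trapped surface in the future. After a rescaling, these data are nearly flat, and the set is open in the norms \eqref{size} among solutions of the constraints with fluid supported in a fixed ball. It contains data without symmetry.
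\end{corollary}

\begin{remark}
Corollary \ref{collapse} and Penrose's theorem show that smallness of the density and of the geometry is not enough for Theorem \ref{main}. Some condition on the velocity is needed. The decay of $\bar k$ in \eqref{size} places us in the center-of-mass frame.

Since $\rho_0$ and $w_0$ are smooth across the surface, the theorem does not cover the physical vacuum boundary. Nor does it cover the liquids of \cite{HHM}, whose density is bounded below and which cannot disperse in this way.
\end{remark}

\subsection{History and related works}
Local existence for relativistic fluids goes back to \cite{FB}. Compactly supported gases were treated by Rendall \cite{Ren} and Brauer--Karp \cite{BK}, using the symmetrization of Makino \cite{Mak}. For liquid bodies, local well-posedness was proved by Miao--Shahshahani \cite{MS} for the hard phase model and by Hao--Huo--Miao \cite{HHM} for barotropic fluids with vorticity. The linear stability of static liquid stars is studied in \cite{HX}.

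The stability of Minkowski space is known in vacuum \cite{CK,LR}, for Vlasov matter \cite{FJS,LT} and for Klein--Gordon fields \cite{IP}. These matter models disperse by themselves, while a small fluid can focus. The stability theorems for the Einstein--Euler system known to us concern cosmological spacetimes, which expand and are filled with fluid; see for instance \cite{RS,HS,FOW}.

In Newtonian physics, Serre and Grassin \cite{Se,Gr} showed that a dispersive initial velocity gives global smooth flows. Condition \eqref{disp} is modeled on theirs. Had\v zi\'c--Jang \cite{HJ} constructed expanding self-gravitating Newtonian gases with a physical vacuum boundary. Disconzi--Hu--Luo \cite{DHL} constructed global relativistic gases with such a boundary, on a fixed Minkowski background. To our knowledge, Theorem \ref{main} is the first result that gives an open set of future complete, asymptotically flat solutions of the Einstein--Euler equations without symmetry.

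Dust collapse in spherical symmetry is classical \cite{Tol,OS}. Collapse from a complete regular past was obtained, in spherical symmetry, for a scalar field by Dafermos \cite{Da} and for Vlasov matter by Andr\'easson \cite{An}. Christodoulou \cite{Ch} formed trapped surfaces in vacuum without symmetry.

\subsection{Main ideas for the proof}
\subsubsection{Equations in harmonic coordinates}
In the gauge $\pa_\mu H^{\mu\nu}=0$, the Einstein equations read \cite[Ch.~6]{PW}
\begin{equation}\label{red}
\fg^{\alpha\beta}\pa_\alpha\pa_\beta H^{\mu\nu}=-16\pi|g|T^{\mu\nu}-\Lambda^{\mu\nu},\qquad
\Lambda^{\mu\nu}=\pa_\alpha H^{\mu\beta}\pa_\beta H^{\nu\alpha}+16\pi|g|\,\mathfrak t^{\mu\nu},
\end{equation}
where the Landau--Lifshitz pseudotensor $\mathfrak t$ is given by
\begin{equation}\label{LL}
\begin{aligned}
16\pi|g|\,\mathfrak t^{\mu\nu}={}&\tfrac12g^{\mu\nu}g_{\alpha\beta}\pa_\lambda H^{\alpha\tau}\pa_\tau H^{\beta\lambda}
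-2g_{\beta\tau}g^{\alpha(\mu}\pa_\lambda H^{\nu)\tau}\pa_\alpha H^{\beta\lambda}
+g_{\alpha\beta}g^{\lambda\tau}\pa_\lambda H^{\mu\alpha}\pa_\tau H^{\nu\beta}\\
&+\tfrac18(2g^{\mu\alpha}g^{\nu\beta}-g^{\mu\nu}g^{\alpha\beta})(2g_{\lambda\tau}g_{\sigma\pi}-g_{\tau\sigma}g_{\lambda\pi})\pa_\alpha H^{\lambda\pi}\pa_\beta H^{\tau\sigma}.
\end{aligned}
\end{equation}

The vector $u$ is a smooth function of $(v,H)$, and the vectors $e_a=\pa u/\pa v^a$ span $u^\perp$. We have $\nabla_\nu u=e_a\pa_\nu v^a+B_\nu$, with $B$ linear in $\pa H$. The last two equations in \eqref{euler} are therefore equivalent to the symmetric hyperbolic system
\begin{equation}\label{sym}
\begin{aligned}
h\,g(e_a,e_b)\,u^\nu\pa_\nu v^a+w\,e_b^\nu\pa_\nu w&=-\zeta\,h\,g(e_b,u^\nu B_\nu),\\
n\,u^\nu\pa_\nu w+w\,e_a^\nu\pa_\nu v^a&=-\zeta\,wB^\nu_\nu
\end{aligned}
\end{equation}
with $\zeta=1$.

On the \emph{tube} $\{x=\alpha+(t-1)\bar v(\alpha):\alpha\in\cO\}\subset\{|x|\le\kappa t\}$ we use the coordinates $\tau=\log t$ and $\alpha$. From now on $\zeta=\zeta(\alpha)\in C_c^\infty(\cO)$ is a cutoff equal to $1$ near $\cK$. It changes only the velocity in the vacuum region, as long as the fluid stays inside $\{\zeta=1\}$. With $\sigma=1/t$ and the invertible matrix $J=\sigma I+(1-\sigma)\nabla\bar v$,
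\[
t(\pa_t+\bar v\cdot\nabla_x)=\pa_\tau,\qquad t\nabla_x=J^{-T}\nabla_\alpha,\qquad t\nabla_x\bar v=I+O(\sigma).
\]

Put $U=(v-\bar v,w)$. We have $u^\nu\pa_\nu\bar v=u^0(v-\bar v)\cdot\nabla_x\bar v$. At $U=H=0$ we also have $e_a^\nu\pa_\nu\bar v^a=u^0\operatorname{div}_x\bar v$. So \eqref{sym} takes the form
\begin{equation}\label{U}
\pa_\tau U+\mathcal DU+(A^0)^{-1}A^j\pa_{\alpha^j}U=\mathcal CU+\zeta\,b\cdot t\pa H,\qquad \mathcal D=\operatorname{diag}\big(1,1,1,\tfrac32(\gamma-1)\big).
\end{equation}
All coefficients are smooth functions of $(\sigma,\alpha,U,H)$, with the following structure.
\begin{itemize}
\item $A^0$ and $A^j$ are symmetric, and $A^j=0$ when $U=0$.
\item $A^0$ is positive, does not depend on $\sigma$, and commutes with $\mathcal D$ when $w=0$.
\item $\mathcal C=0$ when $(\sigma,U,H)=0$.
\end{itemize}
In particular $U$ stays supported in $\operatorname{supp}\zeta$ if it is so initially. The rescaled density $\varrho=t^3\rho$ satisfies
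\begin{equation}\label{rho}
\bD\varrho=c\varrho,\qquad \bD=t(\pa_t+v\cdot\nabla_x)=\pa_\tau+J^{-1}(v-\bar v)\cdot\nabla_\alpha,\qquad c=3-t\,\nabla_\mu u^\mu/u^0,
\end{equation}
and $c=O(\sigma)$ when $U$ and $H$ vanish identically. The working equations are \eqref{red}, \eqref{U} and \eqref{rho}.

\subsubsection{A priori estimates}
The matrix $\mathcal D$ damps the fluid. This damping comes from the motion of the body itself, since the spacetime does not expand.

For the metric we follow Lindblad--Rodnianski \cite{LR}, using their weights, which incorporate the ghost weight of Alinhac \cite{Al}. As in \cite{Li,KL}, we work in coordinates adapted to the Schwarzschild light cones. Then a single term is not integrable in time, and it involves only $\hat H$.

The main obstacle is the coupling at top order. Equation \eqref{rho} controls $\rho$ with one derivative fewer than the usual energy estimate for \eqref{red} requires. The bound on $w$ from \eqref{U} does not make up for this: $\rho$ need not be a smooth function of $w$, and for large $\gamma$ the top-order bound on $w$ decays too slowly.

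However, the material derivative of $\rho$ is as regular as $\rho$. This is used for dust in \cite{FB,HS}, by differentiating the Einstein equations along $u$. We instead split the source into dyadic time intervals and use the fluid velocity as a \emph{multiplier} on each of them (Lemma \ref{gain}). This recovers the derivative with no growth in time, for all equations of state \eqref{eos} at once.

\subsubsection{The iteration}
The same multiplier gives local existence and Cauchy stability in the variables $(H,v,w,\rho)$. In these variables a fluid with small pressure is a regular perturbation of dust. Corollary \ref{collapse} follows by perturbing an explicit dust solution.

\subsection{The initial data}\label{data}
We choose zero shift and lapse $\nu=(\det\bar g)^{-1/6}$ at $t=1$. With the convention $\pa_t\bar g=-2\nu\bar k$, this gives
\[
\begin{gathered}
\fg^{00}=-(\det\bar g)^{2/3},\qquad\fg^{0i}=0,\qquad\fg^{ij}=(\det\bar g)^{1/3}\bar g^{ij},\\
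\pa_t\fg^{00}=0,\qquad\pa_t\fg^{0i}=-\pa_j\fg^{ij},\qquad\pa_t\fg^{ij}=2\nu^2\sqrt{\det\bar g}\,(\bar k^{ij}-\bar g^{ij}\operatorname{tr}\bar k).
\end{gathered}
\]
The gauge condition holds at $t=1$. By the constraints, so does its time derivative. For the fluid we take $U=(\zeta(\nu v_0-\bar v),w_0)$ and $\varrho=\rho_0$. Higher time derivatives are determined by the equations.

We now check that Theorem \ref{main} applies to many data. Let $\mathring\rho\ge0$ be supported in $\cK$, with $\mathring\rho$ and $\mathring\rho^{(\gamma-1)/2}$ smooth. Put $\mathring e=\mathring\rho/(1-|\bar v|^2)$ and assume $\int\mathring e\,\bar v=0$. Let $A$ be the trace-free symmetrized gradient of a decaying vector field, chosen so that $\operatorname{div}A=8\pi\mathring e\,\bar v$. Since the source has zero mean, $A=O(|x|^{-3})$. For small $a>0$, a contraction argument solves
\[
\Delta\psi=-2\pi a\,\mathring e\,\psi^{-3}-\tfrac18a^2|A|^2\psi^{-7},\qquad\psi=1+\frac m{2|x|}+O(a|x|^{-2}),\qquad m=O(a),
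\]
with the corresponding bounds on all derivatives. Then
\[
\bar g=\psi^4\delta,\qquad\bar k^{ij}=a\psi^{-10}A^{ij},\qquad\tilde\rho=a\psi^{-8}\mathring\rho,\qquad\tilde v=\psi^{-2}\bar v
\]
solve the constraints for dust.

To add pressure, keep $(\bar g,\bar k)$ fixed, put $\rho_0=\beta\tilde\rho$, and match the energy and momentum densities:
\begin{equation}\label{invert}
\beta\Big(\frac h{1-|v_0|_{\bar g}^2}-\theta\Big)=\frac1{1-|\tilde v|_{\bar g}^2},\qquad\frac{\beta h\,v_0}{1-|v_0|_{\bar g}^2}=\frac{\tilde v}{1-|\tilde v|_{\bar g}^2}.
\end{equation}
Here $h$ and $\theta$ are smooth functions of $\beta^{\gamma-1}\tilde\rho^{\gamma-1}$. The implicit function theorem gives a smooth solution $(\beta,v_0)$ near $(1,\tilde v)$, and $w_0$ is then smooth. The size of these data tends to zero with $a$.

\subsection{Outline of the paper}
Section \ref{sec2} contains the global a priori estimates. In Section \ref{sec3} we construct local solutions and prove Theorem \ref{main} and Corollary \ref{collapse}.

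\section{A priori estimates}\label{sec2}
Fix $\kappa<\kappa_1<\kappa_2<1$ and a smooth function $\chi_1$ equal to $0$ on $[0,\kappa_1]$ and to $1$ on $[\kappa_2,\infty)$. Put
\[
H_0^{\mu\nu}=\frac{4m}{|x|}\chi_1\Big(\frac{|x|}t\Big)\delta^\mu_0\delta^\nu_0,\qquad\phi=H-H_0,\qquad r=|x|+2m\chi_1\Big(\frac{|x|}t\Big)\log|x|,\qquad x^*=r\omega .
\]
The map $(t,x)\mapsto(t,x^*)$ is a diffeomorphism and is the identity on the tube. From now on $\pa$, $\Box=-\pa_t^2+\Delta$ and the $L^2$ norm $\|\cdot\|$ refer to $(t,x^*)$. We write $\hp$ for derivatives in the harmonic coordinates, and we regard the components $\phi^{\mu\nu}$ as scalar functions.

The letter $Z$ denotes a translation, rotation, boost or the scaling field in $(t,x^*)$. Let
\[
q=r-t,\qquad z=1+|q|,\qquad s=t+r,\qquad W=\begin{cases}1+z^{5/2},&q\ge0,\\1+z^{-1/2},&q\le0.\end{cases}
\]
Then $W'=dW/dq>0$ and $z^{-3/2}W\lesssim W'\lesssim z^{-1}W$.

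Let $\varpi=\chi_2(r/t)\omega$, where $\chi_2=0$ on $[0,\frac14]$ and $\chi_2=1$ on $[\frac12,\infty)$. Put
\[
L_\alpha=(-1,\varpi),\qquad L^\alpha=(1,\varpi),\qquad\bp_\alpha=\pa_\alpha+L_\alpha\pa_t,\qquad\phi_{LL}=L_\alpha L_\beta\phi^{\alpha\beta}.
\]
We define $\hat\phi$ as we did $\hat H$, with $\delta_{ij}-\varpi_i\varpi_j$ in place of the projection. The energies are
\[
\cE[\psi](t)=\sup_{1\le t'\le t}\|W^{1/2}\pa\psi(t')\|+\Big(\int_1^t\|W'^{1/2}\bp\psi\|^2dt'\Big)^{1/2},\qquad\cE_N=\sum_{|I|\le N}\cE[Z^I\phi].
\]
On the tube we also use $\|f\|_k=\sum_{|\beta|\le k}\|\pa_{\tau,\alpha}^\beta f\|_{L^2(\cO,d\alpha)}$. The data of Section \ref{data} satisfy $\cE_N+\|U\|_N+\|\varrho\|_{N-1}\lesssim\ep$ at $t=1$. Implicit constants never depend on $\ep$ or on the time of existence.

\begin{proposition}\label{apriori}
Let $(H,U,\varrho)$ be a smooth solution of \eqref{red}, \eqref{U}, \eqref{rho} on $[1,T)$ with these data, satisfying the gauge condition and with $Z^I\phi$ decaying at spatial infinity. Suppose that
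\begin{equation}\label{boot}
\cE_N(t)\le\ep^{3/4}t^\delta,\qquad\|U\|_N\le\ep^{1/2}.
\end{equation}
If $\ep$ is small, then
\begin{equation}\label{concl}
\cE_N(t)\lesssim\ep t^\delta,\qquad\|U\|_N\lesssim\ep t^{-\lambda},\qquad\|\varrho\|_{N-1}\lesssim\ep .
\end{equation}
\end{proposition}

We assume \eqref{boot} throughout this section.

\subsection{Weighted inequalities}
We write $S(\mu)$ for any function $f$ with $|\pa^jf|\le C_j\mu s^{-j}$ for all $j$. Such a function satisfies $|Z^If|\lesssim\mu$ for all $I$. We use the standard inequalities
\begin{equation}\label{basic}
z|\pa f|+s|\bp f|\lesssim\sum_Z|Zf|,\qquad s\,z^{1/2}W^{1/2}|f|\lesssim\sum_{|I|\le3}\|W^{1/2}Z^If\| .
\end{equation}
The second is the weighted Klainerman--Sobolev inequality \cite[Prop.~14.1]{LR}.

For $r\ge t/2$, the fields $\bp$, $(q/s)\pa$ and $s^{-1}\pa$ span a module over $S(1)$ that is stable under commutation with every $Z$. For $r\le t/2$ we have $z\simeq s$. Together with \eqref{basic}, this gives
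\begin{equation}\label{comm}
\begin{aligned}
|Z^I\bp f|&\lesssim\sum_{|J|\le|I|}\Big(|\bp Z^Jf|+\frac zs|\pa Z^Jf|\Big),\\
z|\bp\pa f|&\lesssim\sum_{|J|\le1}\Big(|\bp Z^Jf|+\frac zs|\pa Z^Jf|\Big).
\end{aligned}
\end{equation}

For $f$ decaying at infinity we have Hardy's inequality
\begin{equation}\label{hardy}
\|\Theta^{1/2}z^{-1}f\|\lesssim\|\Theta^{1/2}\pa_rf\|,\qquad\Theta\in\{W,W'\}.
\end{equation}
Indeed, in both cases there is an increasing function $a(q)>0$ with $a\simeq z^{-1}\Theta$ and $a'\simeq z^{-2}\Theta$. Integrate $\pa_r(r^2af^2)$ in $r$ and apply Cauchy--Schwarz.

We organize the estimates by means of
\begin{align*}
X_k&=\sum_{|I|\le k}\big(|\pa Z^I\phi|+z^{-1}|Z^I\phi|\big),&\tX_k&=X_k+\ep s^{-1+\delta}z^{-1},\\
\bar Y_k&=\sum_{|I|\le k}|\bp Z^I\phi|+(z/s)^{1/2}X_k+\ep s^{-2}\mathbf 1_{q<0},\\
Y_k&=\bar Y_k+z^{-1}\sum_{|I|\le k}|Z^I\phi_{LL}|,&\tY_k&=Y_k+\ep s^{-2+\delta}.
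\end{align*}
For $r\le t/2$ we have $X_k\lesssim Y_k$. So the null structure has to be checked only for $r\ge t/2$, where $\varpi=\omega$.

\begin{lemma}\label{point}
We have $\|W^{1/2}X_N\|\lesssim\cE_N$ and
\begin{gather}
|Z^I(L_\alpha\pa_t\phi^{\alpha\beta})|+|\pa Z^I\phi_{LL}|\lesssim\bar Y_{|I|},\label{gauge}\\
X_{N-3}\lesssim\cE_N\,s^{-1}z^{-1/2}W^{-1/2},\qquad Y_{N-4}\lesssim(\cE_N+\ep)\,s^{-3/2}W^{-1/2},\label{decay}\\
\int_{[2^j,2^{j+1}]\cap[1,T)}\|W'^{1/2}Y_N\|^2dt\lesssim\ep^{3/2}2^{2\delta j}.\label{dyad}
\end{gather}
In particular $\tX_{N-3}\lesssim\ep^{3/4}s^{-1+\delta}z^{-1/2}$ and $\tY_{N-4}\lesssim\ep^{3/4}s^{-3/2+\delta}$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{hardy}. We have $\hp=\pa+S(\ep s^{-1+\delta})\pa$. The divergence $\hp_\alpha H_0^{\alpha\beta}$ is $S(\ep s^{-2})$ and is supported in $\{\kappa_1t\le|x|\le\kappa_2t\}$, where $q<0$ and $z\simeq s$. So the gauge condition gives
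\[
L_\alpha\pa_t\phi^{\alpha\beta}=\bp_\alpha\phi^{\alpha\beta}+S(\ep s^{-1+\delta})\pa\phi+\hp_\alpha H_0^{\alpha\beta}.
\]
Since $\pa_\alpha=\bp_\alpha-L_\alpha\pa_t$ and $\pa L=S(s^{-1})$, this identity and \eqref{comm} imply \eqref{gauge}.

The bound on $\pa Z^I\phi$ in \eqref{decay} is \eqref{basic}. Integrating it in $r$ from infinity gives the bound on $Z^I\phi$. Next, $|\bp Z^I\phi|\lesssim(z/s)X_{|I|+1}$, which gives the bound for $\bar Y_{N-4}$. Integrating \eqref{gauge} from infinity gives the bound for $z^{-1}Z^I\phi_{LL}$.

Finally, \eqref{hardy} with $\Theta=W'$ and \eqref{gauge} give
\[
\|W'^{1/2}Y_N\|\lesssim\|W'^{1/2}\bar Y_N\|\lesssim\sum_{|I|\le N}\|W'^{1/2}\bp Z^I\phi\|+t^{-1/2}\cE_N+\ep t^{-1}.
\]
With \eqref{boot} this proves \eqref{dyad}.
\end{proof}

In the coordinates $(t,x^*)$, the principal part of $\fg^{\alpha\beta}\hp_\alpha\hp_\beta$ is
\[
G^{\alpha\beta}\pa_\alpha\pa_\beta,\qquad G=\eta^{-1}+K,\qquad K=K_0-\phi+S(\ep s^{-1+\delta})\phi .
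\]
Here $K_0=S(\ep s^{-1+\delta})$ is the contribution of $H_0$ and of the change of coordinates. For $|x|\ge\kappa_2t$ we have $L=dq$, and therefore
\[
(K_0)_{LL}=-\Big(1+\frac{4m}{|x|}\Big)+\Big(1+\frac{2m}{|x|}\Big)^2=\frac{4m^2}{|x|^2}.
\]
This cancellation is the reason for introducing $r$. For $|x|\le\kappa_2t$ we have $z\simeq s$. Hence
\begin{equation}\label{K}
\begin{gathered}
|Z^IK|\lesssim z\tX_{|I|},\qquad|Z^IK_{LL}|\lesssim z\tY_{|I|},\\
|\pa K|\lesssim\tX_0,\qquad|\bp K|+|\pa_tK_{LL}|\lesssim\tY_0 .
\end{gathered}
\end{equation}

\subsection{Energy identities}
For a vector field $M$, put
\[
e^\alpha=G^{\alpha\beta}\pa_\beta\psi\,M\psi-\tfrac12M^\alpha G^{\beta\lambda}\pa_\beta\psi\pa_\lambda\psi .
\]
If $G^{\alpha\beta}\pa_\alpha\pa_\beta\psi=F$, then
\begin{equation}\label{id}
\pa_\alpha e^\alpha=F\,M\psi+\pa_\alpha K^{\alpha\beta}\pa_\beta\psi\,M\psi-\tfrac12(MK^{\beta\lambda})\pa_\beta\psi\pa_\lambda\psi+O(|\pa M||\pa\psi|^2).
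\end{equation}

\begin{lemma}\label{energy}
If $G^{\alpha\beta}\pa_\alpha\pa_\beta\psi=F$, then
\[
\cE[\psi](t)\lesssim\|W^{1/2}\pa\psi(1)\|+\int_1^t\|W^{1/2}F\|\,dt' .
\]
The same estimate holds with any later initial time in place of $1$.
\end{lemma}
\begin{proof}
Take $M=\pa_t$, so that $-e^0\simeq|\pa\psi|^2$. Then
\[
\frac d{dt}\int W(-e^0)+\int W'\,e^\alpha\pa_\alpha q=-\int W\pa_\alpha e^\alpha .
\]
The part of $e^\alpha\pa_\alpha q$ without $K$ is $\frac12\sum_i(\pa_i\psi+\omega_i\pa_t\psi)^2$. It equals $\frac12|\bp\psi|^2$ for $r\ge t/2$. For $r\le t/2$ we have $W'|\pa\psi|^2\lesssim t^{-3/2}|\pa\psi|^2$.

In the terms containing $K$, substitute $\pa_\alpha=\bp_\alpha-L_\alpha\pa_t$. By \eqref{K} and $W'\lesssim W/z$, they are bounded by
\[
W\big(\tY_0|\pa\psi|^2+\tX_0|\bp\psi||\pa\psi|\big)\lesssim\ep^{3/4}\big(W'|\bp\psi|^2+t^{-3/2+2\delta}W|\pa\psi|^2\big).
\]
Here we used $(W/W')^{1/2}\tX_0\lesssim\ep^{3/4}t^{-3/4+\delta}$. The first term is absorbed on the left, and Gr\"onwall's inequality finishes the proof.
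\end{proof}

The next lemma gains one derivative for sources that are carried by the fluid.

\begin{lemma}\label{gain}
Let $f$ be supported in the part of the tube where $\alpha\in\operatorname{supp}\zeta$, and suppose that $\|f\|+\|\bD f\|\le A\,t^{-3/2}$. If $G^{\alpha\beta}\pa_\alpha\pa_\beta\psi=Zf$ and $\psi$ has zero data at $t=1$, then $\cE[\psi]\lesssim A$.
\end{lemma}
\begin{proof}
Multiply $v$ by a cutoff in $\alpha$ that equals $1$ on $\operatorname{supp}\zeta$, and extend it by zero. By \eqref{boot}, the result satisfies $|v|\le\kappa_1$ and $|\pa v|\lesssim1/t$. Put $M=\pa_t+v\cdot\nabla$. This field is uniformly timelike, so again $-e^0\simeq|\pa\psi|^2$.

With a dyadic partition of unity in $t$, write $f=\sum_{j\ge0}f_j$, where $f_j$ is supported in $I_j=[t_j,2^{j+1}]$ and $t_j=\max\{1,2^{j-1}\}$. Each $f_j$ satisfies the hypothesis with $CA$ in place of $A$. Let $\psi_j$ be the solution with source $Zf_j$ and zero data at $t_j$.

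The speed of propagation is at most $1+C\ep^{3/4}$. So, for $t\in I_j$, the support of $\psi_j$ lies in $\{q\le-c\,t\}$ for a fixed $c>0$. There $W\simeq1$, $W'\lesssim t^{-3/2}$ and $|\pa K|\lesssim1/t$.

We treat the source term in \eqref{id} with the identity
\begin{equation}\label{swap}
\begin{aligned}
(Zf)(M\psi)={}&(Mf)(Z\psi)+\pa_\alpha\big(f\,(Z^\alpha M\psi-M^\alpha Z\psi)\big)\\
&-f\big((\pa_\alpha Z^\alpha)M\psi-(\pa_\alpha M^\alpha)Z\psi+[Z,M]\psi\big).
\end{aligned}
\end{equation}
On the tube, $|Z^\alpha|\lesssim t$, $|\pa Z^\alpha|+|[Z,M]^\alpha|\lesssim1$ and $tM=\bD$. Integrating \eqref{id} over part of $I_j$ therefore gives
\[
\|\pa\psi_j(t)\|^2\lesssim t\|f_j(t)\|\|\pa\psi_j(t)\|+\int_{t_j}^t\Big(\big(\|f_j\|+\|\bD f_j\|\big)\|\pa\psi_j\|+\frac{\|\pa\psi_j\|^2}{t'}\Big)dt' .
\]
Since $\int_{I_j}dt/t\lesssim1$, we get $\|\pa\psi_j\|\lesssim A2^{-j/2}$ on $I_j$. After time $2^{j+1}$ the equation for $\psi_j$ is homogeneous, and Lemma \ref{energy} applies. Hence $\cE[\psi_j]\lesssim A2^{-j/2}$. Summing over $j$ proves the lemma.
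\end{proof}

\subsection{Higher order equations}
Define $\cN$ by writing \eqref{red} as
\begin{equation}\label{phi}
G^{\alpha\beta}\pa_\alpha\pa_\beta\phi^{\mu\nu}=-16\pi|g|T^{\mu\nu}-\tfrac12L^\mu L^\nu|\pa_t\hat\phi|^2+\cN^{\mu\nu}.
\end{equation}
For $1\le k\le N$, put $k'=\lfloor k/2\rfloor+1$ and
\[
\cR_k=X_k\tY_{k'}+Y_k\tX_{k'}+\ep^2s^{-4}+\ep s^{-3}\mathbf 1_{q<0}.
\]
Let $\tilde Z=Z+2$ for the scaling field and $\tilde Z=Z$ otherwise, so that $\Box Z^I=\tilde Z^I\Box$.

\begin{lemma}\label{higher}
For $|I|\le k$,
\[
|Z^I\cN|+\big|\tilde Z^I(K^{\alpha\beta}\pa_\alpha\pa_\beta\phi)-K^{\alpha\beta}\pa_\alpha\pa_\beta Z^I\phi\big|\lesssim\cR_k .
\]
For $|I|\le k-1$ we also have $|Z^I(K^{\alpha\beta}\pa_\alpha\pa_\beta\phi)|\lesssim\cR_k$.
\end{lemma}
\begin{proof}
\emph{Quadratic terms.} Consider the part of $\Lambda$ that is quadratic in $\pa\phi$ with constant coefficients, in the region $r\ge t/2$. Put $\dot\phi=\pa_t\phi$ and substitute $\pa_\alpha\phi=\bp_\alpha\phi-L_\alpha\dot\phi$. Inspect \eqref{red} and \eqref{LL}. Every resulting term contains a factor $\bp\phi$, $L_\alpha\dot\phi^{\alpha\beta}$ or $L_\alpha L^\alpha=0$, with the single exception of
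\[
L^\mu L^\nu\Big(\tfrac12\dot\phi^{\alpha\beta}\dot\phi_{\alpha\beta}-\tfrac14(\eta_{\alpha\beta}\dot\phi^{\alpha\beta})^2\Big).
\]
If $L_\alpha\dot\phi^{\alpha\beta}=0$, then both contractions involve only the components of $\dot\phi$ tangent to the sphere, and the bracket equals $\frac12|\pa_t\hat\phi|^2$. In general the difference is $S(1)\,(L_\alpha\dot\phi^{\alpha\beta})\,\dot\phi$. By \eqref{comm} and \eqref{gauge}, all the terms left in $\cN$ contribute at most $X_kY_{k'}+Y_kX_{k'}$.

\emph{Terms from $H_0$ and from the change of coordinates.} These have the forms
\[
\begin{gathered}
S(\ep s^{-1+\delta})\pa\phi\,\pa\phi,\qquad S(\ep s^{-2+\delta})\pa\phi,\qquad S(\ep s^{-2+\delta})\phi\,\pa\phi,\\
S(\ep s^{-3})\phi,\qquad S(\ep^2s^{-4}),\qquad\eta^{\alpha\beta}\hp_\alpha\hp_\beta H_0 .
\end{gathered}
\]
The last is $S(\ep s^{-3})$ and is supported in $q<0$. The derivatives $Z^I$ of each of them are bounded by $\cR_k$.

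\emph{Cubic terms.} These have the form $a(H)H\,\hp H\,\hp H$ with $a$ smooth. After applying $Z^I$, at most one factor carries more than $k/2$ vector fields. For $|J|\le k'$ we have $|Z^JH|+z|\pa Z^JH|\lesssim(z/s)^{1/2}$ by \eqref{decay}. So these terms are bounded by
\[
(z/s)^{1/2}(X_k+\ep s^{-2})(X_{k'}+\ep s^{-2})\lesssim\cR_k .
\]

\emph{Quasilinear terms.} We have
\[
K^{\alpha\beta}\pa_\alpha\pa_\beta=K_{LL}\pa_t^2+K^{\alpha\beta}\bp_\alpha\pa_\beta-K^{\alpha\beta}L_\alpha\bp_\beta\pa_t .
\]
The commutator with $Z^I$ is therefore bounded by a sum of terms
\[
|Z^JK_{LL}||\pa^2Z^{J'}\phi|+|Z^JK|\Big(|\bp\pa Z^{J'}\phi|+\frac zs|\pa^2Z^{J'}\phi|\Big)
\]
with $|J|+|J'|\le k$ and $|J'|\le k-1$. By \eqref{basic}, \eqref{comm} and \eqref{K}, such a term is at most $\tY_{|J|}X_{|J'|+1}+\tX_{|J|}Y_{|J'|+1}\lesssim\cR_k$. The same computation proves the last claim.
\end{proof}

\subsection{Estimates for the fluid}
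\begin{lemma}\label{fluid}
We have
\begin{gather}
\|U\|_N\lesssim\Big(\ep+\sup_{t'\le t}t'^{-\delta}\cE_N(t')\Big)t^{-\lambda},\qquad\|\varrho\|_{N-1}+t^\lambda\|\bD\varrho\|_{N-1}\lesssim\ep,\label{Uest}\\
\sum_{|I|\le N-1}\big(\|Z^I(|g|T)\|+\|\bD Z^I(|g|T)\|\big)\lesssim\ep t^{-3/2},\qquad\sum_{|I|\le N-3}|Z^I(|g|T)|\lesssim\ep s^{-3}.\label{Test}
\end{gather}
\end{lemma}
\begin{proof}
On the tube we have $H=\phi$, $z\simeq t$ and $d\alpha\simeq t^{-3}dx$. The fields $\pa_{\tau,\alpha}$ are combinations of the fields $Z$ with coefficients in $S(1)$, and conversely. Hence
\begin{equation}\label{force}
\|H\|_N+\|t\pa H\|_N\lesssim t^{-1/2}\cE_N .
\end{equation}

Apply $\pa_{\tau,\alpha}^\beta$, $|\beta|\le N$, to \eqref{U} and pair with $A^0\pa^\beta U$. Let
\[
\mathfrak e^2=\sum_{|\beta|\le N}\int A^0\pa^\beta U\cdot\pa^\beta U\,d\alpha\simeq\|U\|_N^2 .
\]
Put $\lambda_0=\min\{1,\frac32(\gamma-1)\}>\lambda$. The structure of \eqref{U}, the Sobolev product estimates and \eqref{boot} give the following facts.
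\begin{itemize}
\item $A^0\mathcal D\ge(\lambda_0-C\ep^{1/2})A^0$ as quadratic forms.
\item $|\pa_\tau A^0|+|\pa_{\alpha^j}A^j|\lesssim\ep^{1/2}$.
\item The commutators with $(A^0)^{-1}A^j\pa_{\alpha^j}$ are $O(\|U\|_N^2)$ in $L^2$.
\item $\|\mathcal CU\|_N\lesssim(e^{-\tau}+\ep^{1/2})\|U\|_N$.
\end{itemize}
Therefore
\[
\frac{d\mathfrak e}{d\tau}\le\big(-\lambda_0+C\ep^{1/2}+Ce^{-\tau}\big)\mathfrak e+Ce^{-\tau/2}\cE_N .
\]
Since $\lambda<\lambda_0$ and $\lambda<\frac12-\delta$, the bound on $U$ follows.

In \eqref{rho} we now have
\[
\|c\|_{N-1}+\|J^{-1}(v-\bar v)\|_N\lesssim t^{-1}+\|U\|_N+\|H\|_N\lesssim e^{-\lambda\tau}.
\]
This is integrable in $\tau$. The energy estimate for the transport equation gives $\|\varrho\|_{N-1}\lesssim\ep$. The bound on $\bD\varrho=c\varrho$ then follows from the product estimate.

Finally, $t^3|g|T$ equals $\varrho$ times a smooth function of $(\alpha,U,H)$. So both $t^3|g|T$ and $\bD(t^3|g|T)$ are $O(\ep)$ in $\|\cdot\|_{N-1}$. For $|I|\le N-1$, the commutator $[\bD,Z^I]$ has order at most $N-1$, and its coefficients involve at most $N-1$ derivatives of $U$. This gives the first bound in \eqref{Test}. The second follows by Sobolev embedding.
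\end{proof}

\subsection{Proof of Proposition \ref{apriori}}
\begin{proof}
\textbf{Step 1: sharp decay of $\hat\phi$.} We claim that
\begin{equation}\label{sharp}
|\pa Z^I\hat\phi|\lesssim\ep^{3/4}s^{-1},\qquad|I|\le N-5 .
\end{equation}
For $r\le t/2$ this follows from \eqref{decay}. For $r\ge t/2$ we have $\hat\phi=\Pi(\omega)\phi$, where the projection $\Pi$ annihilates $L^\mu L^\nu$. Thus \eqref{phi} gives
\[
\Box\hat\phi=\Pi\big(\cN-K^{\alpha\beta}\pa_\alpha\pa_\beta\phi-16\pi|g|T\big)+S(s^{-2})Z\phi+S(s^{-2})\phi .
\]
Recall that $(\pa_t+\pa_r)(\pa_t-\pa_r)(r\psi)=-r\Box\psi+r^{-1}\Delta_\omega\psi$. By Lemma \ref{higher} and \eqref{Test},
\begin{equation}\label{transport}
\big|(\pa_t+\pa_r)(\pa_t-\pa_r)(rZ^I\hat\phi)\big|\lesssim s\cR_{|I|+1}+\ep s^{-2}+s^{-1}zX_{|I|+2}.
\end{equation}
By Lemma \ref{point}, the right side is $O(\ep^{3/4}s^{-3/2+2\delta})$, which is integrable.

Integrate along the line on which $q$ and $\omega$ are constant, starting from $\{t=1\}$ or from $\{r=t/2\}$. At the starting point $z\simeq s$, so $|(\pa_t-\pa_r)(rZ^I\hat\phi)|\lesssim\ep^{3/4}$ there, and hence along the whole line. Moreover,
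\[
|Z^I\hat\phi|+s|\bp Z^I\hat\phi|\lesssim zX_{|I|+1}\lesssim\ep^{3/4}.
\]
This proves \eqref{sharp}.

\textbf{Step 2: the error terms.} Since $N\ge12$, we have $N'\le N-4$ and $N/2\le N-5$. By Lemma \ref{point},
\[
\|W^{1/2}\cR_N\|\lesssim\ep^{3/4}t^{-3/2+\delta}\cE_N+\ep^{3/4}t^{-3/4+\delta}\|W'^{1/2}Y_N\|+\ep t^{-5/4}.
\]
By \eqref{dyad} and Cauchy--Schwarz, the middle term has integral $O(\ep^{3/2}2^{j(-1/4+2\delta)})$ over the $j$th dyadic interval. Hence $\int_1^T\|W^{1/2}\cR_N\|\,dt\lesssim\ep$. By \eqref{sharp}, for $|I|\le N$,
\[
\int_1^t\big\|W^{1/2}Z^I(L^\mu L^\nu|\pa_t\hat\phi|^2)\big\|\,dt'\lesssim\ep^{3/4}\int_1^t\frac{\cE_N(t')}{t'}\,dt'\lesssim\ep^{3/2}t^\delta .
\]

\textbf{Step 3: the matter source.} Apply $\tilde Z^I$ to \eqref{phi}. If $|I|\le N-1$, the matter term has norm $O(\ep t^{-3/2})$ by \eqref{Test}, and Lemma \ref{energy} applies.

If $|I|=N$, the matter term is a sum of terms of that kind and of one term $Zf$, where $f=-16\pi Z^{I'}(|g|T)$ and $|I'|=N-1$. Split $Z^I\phi=\psi'+\psi''$, where $\psi''$ has source $Zf$ and zero data. Lemma \ref{gain} and \eqref{Test} give $\cE[\psi'']\lesssim\ep$, and Lemma \ref{energy} applies to $\psi'$.

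Altogether $\cE_N(t)\lesssim\ep+\ep^{3/2}t^\delta$. Inserting this in \eqref{Uest} proves \eqref{concl}.
\end{proof}

\section{Linear theory and iteration}\label{sec3}
\subsection{The local existence theory}
Write $\Psi=(v,w)$ and $M=\pa_t+v\cdot\nabla$. In harmonic coordinates the system has the form
\begin{equation}\label{abstract}
\begin{gathered}
A^\mu(H,\Psi)\pa_\mu\Psi=b(H,\Psi)\pa H,\qquad M\rho=c(H,\Psi,\pa H,\pa\Psi)\rho,\\
\fg^{\alpha\beta}\pa_\alpha\pa_\beta H=-\Lambda+\rho\,\mathcal T(H,\Psi).
\end{gathered}
\end{equation}
The coefficients are smooth and may depend on $(t,x)$, and the fluid unknowns are localized by a cutoff as in \eqref{sym}. In this subsection $|\cdot|_k$ denotes the $L^2$ norm on a time slice of all spacetime derivatives of order at most $k$.

\begin{proposition}\label{local}
Consider smooth data for \eqref{abstract} for which the initial slice is uniformly spacelike, $M$ is uniformly timelike and $w$ is small. No smallness of $H$ or $\rho$ is assumed. Then there is a unique smooth local solution. Its time of existence is bounded below in terms of these uniform bounds and of $|\pa H|_N+|\Psi|_N+|\rho|_{N-1}$. On bounded sets of data, the solution depends continuously on the data in every norm of lower order.
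\end{proposition}
\begin{proof}
Start from a pair $(H',\Psi')$ with the initial Taylor series dictated by the equations. Define the next iterate by solving, in this order, the three linear problems
\[
\begin{gathered}
A^\mu(H',\Psi')\pa_\mu\Psi=b(H',\Psi')\pa H',\qquad M'\rho=c'\rho,\\
\fg'^{\alpha\beta}\pa_\alpha\pa_\beta H=-\Lambda'+\rho\,\mathcal T(H',\Psi').
\end{gathered}
\]
Primes indicate evaluation at $(H',\Psi')$. Suppose that $|\pa H'|_N+|\Psi'|_N\le B$ on an interval of length $T$. Below, $C_0$ depends only on the data.

For small $T$, the standard linear estimates give
\[
|\Psi|_N+|\rho|_{N-1}+|\pa H|_{N-1}\le C_0+C(B)T,\qquad|M'\rho|_{N-1}\le C(B).
\]
After $N$ differentiations, the source of the wave equation is $\pa f$ plus terms bounded by $C(B)$ in $L^2$. Here $f=\pa^{N-1}(\rho\mathcal T')$ satisfies
\[
|f|_0\le C_0+C(B)T,\qquad|M'f|_0\le C(B).
\]
Extend $M'$ to a timelike field and use it as the multiplier. The identity \eqref{swap}, with $Z=\pa$, gives $|\pa H|_N\le C_0+C(B)T$. So the bound $B$ is preserved if $B$ is large and $T$ is small.

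Measure differences of iterates by $|\pa H|_1+|\Psi|_1$. The difference of the densities, and its derivative along $M'$, are controlled in $L^2$ by the transport equation. The difference of the terms $\rho\mathcal T'$ vanishes initially, so its $L^2$ norm carries a factor $T$. The same estimates therefore show that the iteration is a contraction for small $T$. This gives existence, uniqueness and, by interpolation, continuous dependence.

At every higher order the estimates are linear in the highest norms. So smoothness persists as long as the norms of order $N$ stay bounded.
\end{proof}

Outside a compact set, \eqref{abstract} is a system of quasilinear wave equations. There the usual weighted energy estimates propagate the finiteness and continuity of $\cE_N$, together with the decay at spatial infinity.

As long as $\zeta=1$ near the fluid, \eqref{euler} holds there, and so $\nabla_\mu T^{\mu\nu}=0$ everywhere. The Bianchi identity then gives a homogeneous linear wave system for $\hp_\mu H^{\mu\nu}$. Its data vanish by Section \ref{data}. Hence the gauge condition and the full equations \eqref{EE} hold.

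\subsection{Proof of Theorem \ref{main}}
\begin{proof}
\textbf{Step 1: global existence and the motion of the body.} Consider the maximal interval on which \eqref{boot} holds and $\zeta=1$ near the fluid. Proposition \ref{apriori} improves \eqref{boot}. The fluid particles satisfy
\[
d\alpha/d\tau=J^{-1}(v-\bar v)=O(\ep e^{-\lambda\tau})\quad\text{in }C^{N-2},
\]
so they remain within $C\ep$ of $\cK$. By Proposition \ref{local} the solution is global, and \eqref{concl} holds for all $t\ge1$. From now on Lemma \ref{point} holds with $\ep$ in place of $\ep^{3/4}$ in the pointwise bounds.

In the variable $\alpha$, the flow converges in $C^1$ to a diffeomorphism within $C\ep$ of the identity. Also $x/t=\bar v(\alpha)+O(1/t)$. This gives $v_\infty$ and the bound on $v-x/t$. By \eqref{Uest}, $\pa_\tau\varrho=O(\ep e^{-\lambda\tau})$ uniformly, which gives $\rho_\infty$. Since $\bD\varrho=c\varrho$ with $c$ integrable in $\tau$, the limit is positive exactly on $v_\infty(\Omega_1)$. This proves (ii).

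\textbf{Step 2: decay of the metric.} By \eqref{phi}, \eqref{Test} and Lemmas \ref{point} and \ref{higher},
\[
|\Box Z^I\phi|\lesssim\ep s^{-2+2\delta}z^{-1},\qquad|I|\le N-5 .
\]
At $t=1$ we have $|Z^I\phi|+s|\pa Z^I\phi|\lesssim\ep s^{-7/4}$. By Kirchhoff's formula, the free wave with these data is $O(\ep s^{-1})$.

The retarded fundamental solution has a sign. So the inhomogeneous part is bounded by the radial solution with the radial majorant above as its source. In the radial formula, $t'+r'$ ranges over $[t-r,t+r]$, and the integral of $z^{-1}$ in $t'-r'$ costs a logarithm. The resulting bound is
\[
\frac{C\ep}r\int_{\max\{1,t-r\}}^{t+r}s'^{\,-1+3\delta}\,ds'\lesssim\ep s^{-1+3\delta}.
\]
Using \eqref{basic}, we conclude that
\begin{equation}\label{better}
|Z^I\phi|\lesssim\ep s^{-1+3\delta}\quad(|I|\le N-5),\qquad X_{N-6}\lesssim\ep s^{-1+3\delta}z^{-1}.
\end{equation}
This gives the bound on $g-\eta$ in (i).

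\textbf{Step 3: geodesic completeness.} In the coordinates $(t,x^*)$ the inverse metric is $|g|^{-1/2}G$, where $|g|$ is the determinant in the harmonic coordinates. Let $\mathsf p$ be the momentum covector of a future directed causal geodesic. Write
\[
\xi=\mathsf p/|\mathsf p_0|=dq+d,\qquad\mu=-G(\xi,\xi)\ge0 .
\]
The covector $d$ is bounded and has no time component.

We have $|K(dq,dq)|+|K|^2\lesssim zs^{-3/2+\delta}$ and $|(\pa_tK)(dq,dq)|\lesssim s^{-3/2+\delta}$. For $r\ge t/2$ these bounds follow from \eqref{K}, and for $r\le t/2$ they follow from the bound on $\tX_0$. Expanding $G(\xi,\xi)$ gives
\[
-2G(dq,\xi)=\mu+|d|^2+O\big(|K(dq,dq)|+|K||d|\big).
\]
Along the geodesic, $\frac{dq}{dt}=G(dq,\xi)/G(dt,\xi)$ and $G(dt,\xi)=1+O(|K|)$. Hence
\begin{equation}\label{mono}
\tfrac14(\mu+|d|^2)\le-\frac{dq}{dt}+Czs^{-3/2+\delta}.
\end{equation}

Hamilton's equation for $\mathsf p_0$ and the bound $\tX_0\lesssim s^{-1+\delta}z^{-1/2}$ give
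\[
\Big|\frac d{dt}\log|\mathsf p_0|\Big|\lesssim s^{-3/2+\delta}+\tX_0(|d|+\mu)\lesssim t^{-3/2+\delta}+z^{-5/4}(\mu+|d|^2).
\]
By \eqref{mono} and $\int_\R z^{-5/4}dq<\infty$, the right side is integrable in $t$. So $|\mathsf p_0|$ is bounded above and below, and $t$ is comparable to the affine parameter. The geodesic is therefore future complete. This proves (i).

\textbf{Step 4: the energy balance.} Insert \eqref{better} in \eqref{transport} with $I=0$. The right side becomes
\[
O\big(\ep s^{-3/2+4\delta}z^{-1}+\ep s^{-2+3\delta}\big).
\]
Integrate as before, from a point where $s\simeq z$. We find that $(\pa_t-\pa_r)(r\hat\phi)$ converges as $t\to\infty$ at fixed $(q,\omega)$, and is $O(\ep z^{-1+3\delta})$. Also $(\pa_t+\pa_r)(r\hat\phi)=O(\ep s^{-1+3\delta})$. Since $\hat\phi=\hat H$ for $r\ge t/2$, the news exists, and
\begin{equation}\label{dom}
r\pa_t\hat\phi\to\Xi,\qquad|r\pa_t\hat\phi|\lesssim\ep z^{-1+3\delta}\quad(r\ge t/2).
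\end{equation}

The Einstein equations imply the identity \cite[Ch.~6]{PW}
\[
16\pi|g|(T^{00}+\mathfrak t^{00})=\hp_j\hp_k\big(\fg^{00}\fg^{jk}-\fg^{0j}\fg^{0k}\big).
\]
Integrate it over a time slice. By \eqref{decay}, only $H_0$ contributes to the surface term at infinity, and we obtain
\[
m=\int|g|(T^{00}+\mathfrak t^{00})\,dx\qquad\text{for every }t\ge1 .
\]
By Step 1, the integral of $|g|T^{00}$ tends to $\int\rho_\infty(1-|y|^2)^{-1}dy$. The computation in Lemma \ref{higher} applies to \eqref{LL} and gives
\[
16\pi|g|\,\mathfrak t^{00}=\tfrac12|\pa_t\hat\phi|^2+O\big(X_0Y_0+\ep s^{-2}X_0+\ep^2s^{-4}\big).
\]
Use \eqref{decay} for $q>0$, and \eqref{decay} together with \eqref{better} for $q<0$. The error then has integral $O(t^{-1/2+5\delta})$. The region $r\le t/2$ contributes $O(t^{-1+6\delta})$ to $\int|\pa_t\hat\phi|^2$. In the remaining region we apply \eqref{dom} and dominated convergence, noting that $dx/dx^*\to1$ uniformly. This proves \eqref{balance}.
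\end{proof}

\subsection{Proof of Corollary \ref{collapse}}
\begin{proof}
\textbf{Step 1: a dust solution.} Let $\beta\ge0$ be a function on $[0,\infty)$ that is constant near $0$, positive exactly on $[0,\frac12)$, and has all its positive powers smooth. For small $\mu>0$ put $\mathsf M(a)=\mu\int_0^a\beta(a')a'^2da'$. Define $R(T,a)$ for $T>0$ by
\[
T=\int_0^R\big(a^2+2\mathsf M(a)/R'\big)^{-1/2}dR' .
\]
The integrand decreases strictly in $a$, so $\pa_aR>0$. Therefore
\[
g=-dT^2+\frac{(\pa_aR)^2}{1+a^2}\,da^2+R^2d\omega^2,\qquad u=\pa_T,\qquad4\pi\rho=\frac{\mathsf M'}{R^2\pa_aR}
\]
is a smooth Lema\^itre--Tolman dust solution \cite{Tol}. It is a Friedmann solution near $a=0$, and it is Schwarzschild for $a\ge\frac12$. We continue it beyond $a=2$ by the Schwarzschild exterior, as in \cite{OS}.

With $R=aA$ and $b=\mathsf M/a^3$, the integral is explicit:
\[
T=\sqrt{A(A+2b)}-2b\operatorname{arsinh}\sqrt{A/(2b)} .
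\]
So $A=T+O(\mu|\log\mu|)$ in every $C^k$ norm on compact subsets of $\{T>0\}$. In the coordinates $t=T\sqrt{1+a^2}$ and $x=Ta\,\omega$, the metric is thus within $O(\mu|\log\mu|)$ of $\eta$ on such sets. Moreover $v=x/t$.

On $1\le a\le2$, near $t=1$, the suitably normalized Schwarzschild time and the isotropic radius are within the same error of $t$ and $|x|$. We can therefore join the slice $\{t=1,\ a\le1\}$ to a static Schwarzschild slice in isotropic coordinates. The resulting data have size $O(\mu|\log\mu|)$ relative to the dispersive pair
\[
\cK=\{|x|\le\tfrac12\},\qquad\bar v(\alpha)=\alpha .
\]
Fix $\mu$ so that this size is less than $\ep_0/2$.

\textbf{Step 2: perturbation.} Reverse the time orientation, so that $T$ decreases to the future. For small $T$ the sphere $a=\frac14$ is contracting and has $R<2\mathsf M$, so it is trapped. It lies in the domain of dependence of the initial slice, and the part of its past to the future of that slice is compact.

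Cover this compact region by finitely many harmonic charts. Proposition \ref{local} and finite speed of propagation show that the trapped surface persists for all solutions of the constraints with $(\bar g,\bar k,\rho_0,w_0,v_0)$ close to the dust data. In particular $w_0$ may be small and nonzero. By Theorem \ref{main}, the same data have past complete developments.

It remains to find such data for the given equation of state. Replace $p(\rho)$ by $a_0^2p(a_0^{-2}\rho)$ with $a_0$ large. This leaves $n$, $\theta$ and $\ep_0$ unchanged. Solving \eqref{invert} for this law gives data that converge to the dust data, with $w_0\to0$, as $a_0\to\infty$. The scaling \eqref{scale} restores the original law.

Finally, perturb $(\bar g,\bar k)$ by arbitrary small tensors compactly supported in $\{\rho_0>0\}$. Define the energy and momentum densities by the constraints, and solve for $(\rho_0,v_0)$ as in \eqref{invert}. This produces data in the same open set, and generic such data have no symmetry.
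\end{proof}

\end{document}
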